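# The Payne–Pólya–Weinberger conjecture is false for the fractional Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bañuelos and Kulczycki conjectured that balls maximize the ratio $\lambda_2/\lambda_1$ of Dirichlet eigenvalues of $(-\Delta)^s$. We disprove this for every $s\in(0,1)$ and every dimension $d\ge2$. The counterexamples are uniformly convex, real-analytic, and arbitrarily close to a ball. We then prove a symmetrization theorem that controls $\lambda_1$ and $\lambda_2$ simultaneously. It shows that the sharp universal bound for $\lambda_2/\lambda_1$ is the supremum of this ratio over nonnegative radial potentials. No bounded domain attains the bound.

## 1. Introduction

Throughout, $d\ge2$, $0<s<1$, $A=(-\Delta)^s$, and $B$ is the unit ball. Put
$$\mathcal E(u)=\int|\xi|^{2s}|\hat u|^2\,d\xi=\frac12\iint K(x-y)|u(x)-u(y)|^2\,dx\,dy,\qquad K(x)=c_{d,s}|x|^{-d-2s}.$$
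We use the same notation for vector-valued $u$. For a bounded open set $\Omega$, let $H_0^s(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in $H^s(\mathbb R^d)$. For bounded $V\ge0$, let $\lambda_j(\Omega,V)$ be the eigenvalues of the form $\mathcal E(u)+\int Vu^2$ on this space, and set
$$\mathcal R(\Omega,V)=\lambda_2(\Omega,V)/\lambda_1(\Omega,V).$$
We omit $V$ when it is zero.

**Previous results.** For the Laplacian, Payne, Pólya and Weinberger [PPW] conjectured, and Ashbaugh and Benguria [AB] proved, that balls maximize $\lambda_2/\lambda_1$. Bañuelos and Kulczycki [BK, Conjecture 4.1(i)] conjectured that
$$\mathcal R(\Omega)\le\mathcal R(B)\qquad\text{for all }0<s<1\text{ and all bounded domains }\Omega.$$
Harrell and Yıldırım Yolcu [HY] proved the universal bound $\mathcal R(\Omega)\le(d+1)/(d-1)$ for $s=\frac12$. Chen and Zeng [CZ] obtained universal inequalities for other non-integer orders. To my knowledge, the conjecture was open and the sharp bound had not been characterized for any $s<1$.

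In related recent work, Bobkov and Parini [BP] disproved the fractional Szegő–Weinberger inequality, which concerns the Neumann problem. Goldman, Novaga and Ruffini [GNR] computed the second shape variation of the fractional torsion energy for $s=\frac12$.

**New results.** The conjecture fails even locally and within the class of convex domains.

**Theorem 1.** *Let $d\ge2$ and $0<s<1$. Let $m$ be a sufficiently large multiple of $4$, and put*
$$Y(x)=\sum_{j<k}\operatorname{Re}(x_j+ix_k)^m,\qquad \Omega_\varepsilon=\{rx:\ |x|=1,\ 0\le r<1+\varepsilon Y(x)\}.$$
*Then $\mathcal R(\Omega_\varepsilon)=\mathcal R(B)+c\,\varepsilon^2+o(\varepsilon^2)$ as $\varepsilon\to0$, with $c>0$.*

For small $\varepsilon$ these domains are uniformly convex with real-analytic boundary. Radial symmetry nevertheless governs the problem once potentials are allowed.

**Theorem 2.** *Let $\Omega$ be bounded and open, let $0\le W\in L^\infty(\Omega)$, and let $\lambda>\lambda_1(\Omega,W)$ and $0<\mu<\lambda_2(\Omega,W)$. There are a ball $B_R$ and a smooth radial potential $V\ge0$ such that*
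$$\lambda_1(B_R,V)<\lambda,\qquad\lambda_2(B_R,V)>\mu.$$
*The same holds for the Klein–Gordon operators $(-\Delta+M^2)^s$.*

**Theorem 3.** *Let $\Lambda=\sup\{\mathcal R(B,V):V\ge0\text{ bounded and radial}\}$.*

*(a) $\mathcal R(\Omega,W)\le\Lambda$ for all $\Omega,W$ as above. Moreover, $\Lambda$ is the supremum of $\mathcal R(\Omega)$ over smooth bounded connected domains.*

*(b) $\Lambda\le(d+2s)/(d-2s)$.*

*(c) $\mathcal R(\Omega)<\Lambda$ for every bounded open set $\Omega$.*

Thus the sharp constant is the value of a variational problem for one function of one variable. I do not evaluate it in closed form. At $s=\frac12$, the upper bound in (b) is the constant of [HY].

## 2. Radial calculus on the ball

### 2.1. Results used

For $2n\in\{2,3,\dots\}$, write radial functions on $\mathbb R^{2n}$ as functions of $t=|x|^2$, and let $A_n$ be the fractional Laplacian acting on them. Let $z_n>0$ be the ground state of the unit ball of $\mathbb R^{2n}$, with eigenvalue $e_n$. Functions on the ball are extended by zero. Set
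$$\nu=d/2,\qquad \theta=t\frac d{dt},\qquad\omega(t)=(1-t)^{s-1},\qquad \ell(f)=\lim_{t\uparrow1}\frac{f(t)}{(1-t)^s}.$$

**(F1)** *Bochner's relation* [DKK]. If $Y$ is a homogeneous harmonic polynomial of degree $l$ on $\mathbb R^d$, then $A[Yf(|x|^2)]=Y\,(A_{\nu+l}f)(|x|^2)$. The same relation holds for other radial Fourier multipliers.

**(F2)** [FFTW, BBDG] We have $\lambda_2(B)=e_{\nu+1}$, and the eigenspace is spanned by the $d$ functions $x_jz_{\nu+1}(|x|^2)$.

**(F3)** We have $z_n\in C^\infty[0,1)$ and $|z_n^{(j)}(t)|\le C_j(1-t)^{s-j}$ [RS]. Also $A_n\omega=0$ in the ball [Bo].

**(F4)** [DFGP, Theorem 1.3] The function $g=(-\Delta-e_n^{1/s})z_n$ satisfies $g>0$ and $\Delta g>0$ in the ball. The reason is that $(\xi-e_n^{1/s})/(\xi^s-e_n)$ is a complete Bernstein function. Hence, in the ball, $g$ is a positive mixture of Bessel potentials of the positive exterior measure $e_nz_n-A_nz_n$.

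**(F5)** *Hadamard's formula* [DFW]. Deform a smooth domain with velocity $X$. Along a branch of normalized eigenfunctions $u$ whose pullbacks are $C^1$ in $H_0^s$,
$$\lambda'=-\Gamma(1+s)^2\int_{\partial\Omega}(u/\delta^s)^2\,X\cdot\mathbf n,\qquad\delta=\operatorname{dist}(\cdot,\partial\Omega).$$

**(F6)** [Gr, Theorems 2.2 and 3.2] For small $\eta>0$, let $\mathcal D$ be the transmission space $C_*^{s(2s+\eta)}(\overline B)$. Then $A:\mathcal D\to C^\eta(\overline B)$ is an isomorphism, and $u\mapsto u/\delta^s$ is bounded from $\mathcal D$ to $C(\overline B)$. Every classical pseudodifferential operator of order $2s$ with even symbol maps $\mathcal D$ boundedly into $C^\eta(\overline B)$.

### 2.2. The Green operator

Define
$$E_nf(t)=\frac1{\Gamma(s)}\int_0^1\omega(\sigma)\sigma^{n-1}f(\sigma t)\,d\sigma,\qquad Iv(t)=\frac{4^{-s}}{\Gamma(s)}\int_t^1(\tau-t)^{s-1}v(\tau)\,d\tau.$$
The radial Green operator of the unit ball of $\mathbb R^{2n}$ is
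$$G_n=IE_n.$$
To see this, replace the upper limit in $I$ by $\infty$. Then $IE_n$ is Rubin's factorization of the radial Riesz potential, as one checks on powers of $t$. Extend a polynomial $f$ from $(0,1)$ to $t>1$ by solving the Abel equation $E_nf=0$ there. The Riesz potential of the extension is continuous, vanishes for $t\ge1$, and equals $IE_nf$ for $t<1$. This identifies the Green kernel.

The kernel of $G_n$ is positive and symmetric with respect to $t^{n-1}dt$. Directly from the definitions,
$$G_n1=\frac{4^{-s}\Gamma(n)}{\Gamma(1+s)\Gamma(n+s)}(1-t)^s,\qquad G_n\omega=O((1-t)^{2s-1})=o(\omega).\tag{1}$$
For $f\in C[0,1]$,
$$\ell(G_nf)=c_s\int_0^1\omega\,t^{n-1}f\,dt,\qquad c_s=\frac{4^{-s}}{\Gamma(s)\Gamma(1+s)}.\tag{2}$$
In particular $\ell(z_n)>0$.

If $v\in C[0,1]\cap C^1[0,1)$ and $v'\in L^1$, differentiation gives
$$(Iv)'=Iv'-s\ell(Iv)\omega,\qquad\theta Iv=I(\theta v+sv)-s\ell(Iv)\omega.\tag{3}$$
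Apply this to $z_n=e_nIE_nz_n$, noting that $(E_nz_n)'=E_{n+1}z_n'=O(\omega)$. We obtain
$$z_n'=e_nG_{n+1}z_n'-s\ell(z_n)\omega,\tag{4}$$
$$\theta z_n=sz_n+e_nG_n\theta z_n-s\ell(z_n)\omega.\tag{5}$$
By (1), $z_n'=-s\ell(z_n)\omega+o(\omega)$ as $t\uparrow1$.

### 2.3. Monotonicity in the dimension

For $s>\frac12$ define the finite number
$$\kappa_n=\frac{\int_0^1\frac t{1-t}\,\omega z_nt^{n-1}dt}{\int_0^1\omega z_nt^{n-1}dt}.$$

**Lemma 4.** *If $s>\frac12$, then $\kappa_{n+1}\ge\kappa_n$.*

*Proof.* Put $N_n=-(\theta+n)z_n'=-\frac14\Delta z_n$.

*Step 1: two monotonicity properties.* By (F4), $z_n$ is decreasing and $g$ is increasing. Hence $N_n/z_n$ is positive and increasing.

The function $\beta=-\theta z_n/z_n$ satisfies
$$\theta\beta=tN_n/z_n-(n-1)\beta+\beta^2.$$
Since $z_n'(0)=-N_n(0)/n<0$, we have $\theta\beta>0$ for small $t>0$. At a first zero of $\theta\beta$ we would have $\theta^2\beta=\theta(tN_n/z_n)>0$, which is impossible. So $\beta$ is increasing. Consequently, for each $\sigma>1$,
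$$t\mapsto z_n(\sigma t)/z_n(t)\quad\text{is nonincreasing on }(0,1).\tag{6}$$

*Step 2: an equation for $N_n$.* Since $s>\frac12$, the function $E_{n+1}z_n'$ is continuous on $[0,1]$. Its derivative is $O((1-t)^{2s-2})$, which is integrable. Apply $-(\theta+n)$ to (4), using (3) and the identity
$$(\theta+n+s)E_{n+1}=E_n(\theta+n),$$
which can be checked on monomials. Since $\theta\omega=(1-s)\frac t{1-t}\omega$, we find
$$N_n-e_nG_nN_n=s(1-s)\ell(z_n)\Big(\frac t{1-t}-\kappa\Big)\omega\tag{7}$$
for some constant $\kappa$. The left side is orthogonal to $z_n$ with respect to $t^{n-1}dt$, so $\kappa=\kappa_n$. These integrals, and those below, converge absolutely because $2s-2>-1$.

*Step 3: comparison.* Let $f=z_n/t$, so that $E_{n+1}f=(E_nz_n)/t$. The elementary identity
$$\frac t\tau(\tau-t)^{s-1}=(\tau-t)^{s-1}-st^s\int_t^\tau(\tau-\rho)^{s-1}\rho^{-1-s}d\rho$$
and Fubini's theorem give
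$$\frac{e_nG_{n+1}f(t)}{f(t)}=1-s\int_1^\infty\frac{z_n(\sigma t)}{z_n(t)}\,\sigma^{-1-s}d\sigma.$$
By (6), this is nondecreasing in $t$.

Put $h=f-e_{n+1}G_{n+1}f$. Then $h/f$ is nonincreasing and $\int_0^1hz_{n+1}t^ndt=0$. So there is $t_0\in(0,1)$ with $h\ge0$ on $(0,t_0)$ and $h\le0$ on $(t_0,1)$. Let $c_0=N_{n+1}(t_0)/z_{n+1}(t_0)$. By Step 1,
$$0\ge\int_0^1h\,(N_{n+1}-c_0z_{n+1})\,t^ndt=\int_0^1f\,(N_{n+1}-e_{n+1}G_{n+1}N_{n+1})\,t^ndt.$$
By (7), this says that $\int_0^1\big(\frac t{1-t}-\kappa_{n+1}\big)\omega z_nt^{n-1}dt\le0$. ∎

### 2.4. Boundary values at high angular frequency

Put $a_k=\int_0^1\omega^2(1-t^k)\,dt$. This increasing sequence is bounded exactly when $s>\frac12$.

**Lemma 5.** *Fix $n$ and a function $\rho\in C[0,1]$ for which $\ell(\rho)$ exists. Suppose that $U\in C[0,1]$ and that $w=U-2\theta z_n-\rho$ solves $A_{n+k}w=e_nw$ in the ball. Then, as $k\to\infty$,*
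$$\frac{\ell(U)}{\ell(z_n)}=2s+\frac{\ell(\rho)}{\ell(z_n)}-2n-2(1-s)\kappa_n+o(1)\qquad\text{if }s>\tfrac12,$$
$$\frac{\ell(U)}{\ell(z_n)}=-\big(2sc_se_n+o(1)\big)a_k\qquad\text{if }s\le\tfrac12.$$

*Proof.* Write $z=z_n$ and $e=e_n$. The function
$$H=w-eG_{n+k}w-2s\ell(z)\omega$$
is $s$-harmonic in the ball, zero outside, and $o(\omega)$ at the boundary. For $\epsilon>0$, the $s$-harmonic functions $\epsilon\omega\pm H$ tend to $+\infty$ at the boundary and cannot have a negative minimum. Hence $H=0$. Combining this with (5) gives
$$U-\rho=2sz+2e(G_n-G_{n+k})\theta z+eG_{n+k}(U-\rho).\tag{8}$$

Now
$$(E_n-E_{n+k})\theta z\,(t)=\frac1{\Gamma(s)}\int_0^1\omega(\sigma)\sigma^{n-1}(1-\sigma^k)\,(\theta z)(\sigma t)\,d\sigma.$$
Since $|(\theta z)(\sigma t)|\le C\omega(\sigma)$, this function is continuous on $[0,1]$ and bounded by $Ca_k$. By (1), $G_{n+k}1\le Ck^{-s}(1-t)^s$. So (8) gives $\|U-\rho\|_\infty\le Ca_k$ for large $k$. Applying $\ell$ to (8),
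$$\ell(U)=\ell(\rho)+2s\ell(z)+2c_se\int_0^1\omega\,t^n(1-t^k)z'\,dt+O(a_kk^{-s}).$$

If $s\le\frac12$, the integral equals $-(s\ell(z)+o(1))a_k$, because $z'\sim-s\ell(z)\omega$ and $a_k\to\infty$.

If $s>\frac12$, the integral converges to
$$\int_0^1\omega\,t^nz'\,dt=-\big(n+(1-s)\kappa_n\big)\int_0^1\omega\,t^{n-1}z\,dt.$$
By (2), the last integral is $\ell(z)/(c_se)$. ∎

## 3. Proof of Theorem 1

Write $z=z_\nu$, $\zeta=z_{\nu+1}$, $\lambda=e_\nu$ and $\mu=e_{\nu+1}$. Normalize $u_0=z(|x|^2)$ and the vector field $\Psi_0=x\,\zeta(|x|^2)$ in $L^2(\mathbb R^d)$. Applying (F5) to dilations gives
$$\ell(z)^2/\lambda=\ell(\zeta)^2/\mu.\tag{9}$$

The polynomial $Y$ is harmonic and nonzero. Since $4\mid m$, it is invariant under the group $\mathcal G$ of signed permutations of the coordinates. Let $X=Y(x)x$ near $\overline B$, cut off radially, and let $T_\varepsilon=\mathrm{id}+\varepsilon X$. Then $\Omega_\varepsilon=T_\varepsilon B$ for small $\varepsilon$.

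**Step 1: smooth branches.** Let $A^\varepsilon u=[A(u\circ T_\varepsilon^{-1})]\circ T_\varepsilon$. Write $T_\varepsilon x-T_\varepsilon y=L\,(x-y)$, where $L=\int_0^1DT_\varepsilon(y+\tau(x-y))\,d\tau$. Then $A^\varepsilon$ is the pseudodifferential operator with amplitude
$$\det DT_\varepsilon(y)\,(\det L)^{-1}\,|L^{-\top}\xi|^{2s}.$$
This amplitude is even and homogeneous in $\xi$, and smooth in $(\varepsilon,x,y)$. Its part near $\xi=0$ contributes a smooth kernel. By (F6) and the closed graph theorem, the operator depends continuously, in the norm of maps $\mathcal D\to C^\eta(\overline B)$, on such an amplitude. Hence $\varepsilon\mapsto A^\varepsilon$ is smooth in that norm.

The operators $A-\lambda$ and $A-\mu$ are Fredholm of index zero between these spaces. The eigenvalue $\lambda$ is simple. Since $\mathcal G$ commutes only with scalar matrices, (F2) shows that $\mu$ is simple on $\mathcal G$-equivariant vector fields.

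The implicit function theorem therefore gives smooth branches $(\lambda_\varepsilon,u_\varepsilon)$ in $\mathbb R\times\mathcal D$ and $(\mu_\varepsilon,\Psi_\varepsilon)$ in $\mathbb R\times\mathcal D^d$. Here $u_\varepsilon\circ T_\varepsilon^{-1}$ and $\Psi_\varepsilon\circ T_\varepsilon^{-1}$ are normalized eigenfunctions on $\Omega_\varepsilon$. The $d$ components of $\Psi_\varepsilon$ are linearly independent. By (F2) and continuity of the eigenvalues,
$$\lambda_1(\Omega_\varepsilon)=\lambda_\varepsilon,\qquad\lambda_2(\Omega_\varepsilon)=\dots=\lambda_{d+1}(\Omega_\varepsilon)=\mu_\varepsilon.$$

**Step 2: the second variation.** For a function $u$ on $B$, let $\ell(u)$ denote the boundary value of $u/(1-|x|^2)^s$. Put $F(\varepsilon)=\log(\mu_\varepsilon/\lambda_\varepsilon)$. Pulling (F5) back to $\partial B$ gives
$$F'(\varepsilon)=\int_{\partial B}\Big(\frac{\ell(u_\varepsilon)^2}{\lambda_\varepsilon}-\frac{|\ell(\Psi_\varepsilon)|^2}{\mu_\varepsilon}\Big)J_\varepsilon.$$
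The weight $J_\varepsilon$ depends only on the deformation, is continuous in $\varepsilon$, and satisfies $J_0=4^s\Gamma(1+s)^2Y$. By (9), the bracket vanishes identically at $\varepsilon=0$. Hence $F'(0)=0$ and
$$F''(0)=C\int_{\partial B}\Big(\frac{\ell(\dot u)}{\ell(z)}-\frac{x\cdot\ell(\dot\Psi)}{\ell(\zeta)}\Big)Y,\qquad C>0,\tag{10}$$
where dots denote $\varepsilon$-derivatives at $0$.

**Step 3: separation of variables.** Since $\int_{\partial B}Y=0$, (F5) gives $\dot\lambda=\dot\mu=0$. Differentiating the eigenvalue equations on $\Omega_\varepsilon$ in the sense of distributions gives
$$(A-\lambda)(\dot u-2Y\theta z)=0,\qquad(A-\mu)\big(\dot\Psi-Yx\,(2\theta\zeta+\zeta)\big)=0\quad\text{in }B.$$
In particular, $\dot u$ and $\dot\Psi$ are smooth inside $B$.

Decompose
$$Yx=Y_++|x|^2Y_-,\qquad Y_-=\frac{\nabla Y}{2m+d-2}.$$
The components of $Y_\pm$ are harmonic of degree $m\pm1$. By orthogonality and Euler's identity, in $L^2(\partial B)$,
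$$\|Y_-\|^2=p\|Y\|^2,\qquad\|Y_+\|^2=(1-p)\|Y\|^2,\qquad p=\frac m{2m+d-2}.$$

Let $Y\,U(t)$ be the angular projection of $\dot u$ onto $Y$, and let $Y_\pm U_\pm(t)$ be the angular projections of $\dot\Psi$ onto $Y_\pm$. The profiles $U,U_\pm$ lie in $C[0,1]$; at $t=0$ this follows from interior smoothness. By (10), $F''(0)$ is a positive multiple of
$$Q_m=\frac{\ell(U)}{\ell(z)}-\frac{(1-p)\,\ell(U_+)+p\,\ell(U_-)}{\ell(\zeta)}.$$
By (F1), Lemma 5 applies with the following data.

| Profile | $n$ | $k$ | $\rho$ | $\ell(\rho)/\ell(z_n)$ |
|---|---|---|---|---|
| $U$ | $\nu$ | $m$ | $0$ | $0$ |
| $U_+$ | $\nu+1$ | $m$ | $\zeta$ | $1$ |
| $U_-$ | $\nu+1$ | $m-2$ | $t\zeta-2(1-t)\theta\zeta$ | $1+2s$ |

**Step 4: the sign.** Let $m\to\infty$, so that $p\to\frac12$.

If $s\le\frac12$, then $a_{m-2}/a_m\to1$, and
$$Q_m/a_m\to2sc_s(\mu-\lambda)>0.$$

If $s>\frac12$, then
$$Q_m\to\big[2s-2\nu-2(1-s)\kappa_\nu\big]-\big[2s+(1+s)-2(\nu+1)-2(1-s)\kappa_{\nu+1}\big].$$
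This limit equals
$$(1-s)\big(1+2(\kappa_{\nu+1}-\kappa_\nu)\big),$$
which is at least $1-s>0$ by Lemma 4.

In both cases $F''(0)>0$ for all large $m$. This proves Theorem 1. ∎

The factor $1-s$ is consistent with the Ashbaugh–Benguria theorem at $s=1$.

## 4. Proof of Theorem 2

Call $(\lambda,\mu)$ *realizable* if for every $\epsilon>0$ there are $R$ and a smooth radial $V\ge0$ with
$$\lambda_1(B_R,V)<\lambda+\epsilon,\qquad\lambda_2(B_R,V)>\mu-\epsilon.$$
The hypotheses of Theorem 2 are strict, so it suffices to prove realizability.

Let $\mathcal P$ be the class of maps
$$P=(g_1x,\dots,g_Nx,q_1,\dots,q_N),$$
where $N$ is arbitrary and $g_i,q_i\in C_c^\infty(\mathbb R^d)$ are radial. Define
$$\mathcal Q_w(P)=\mathcal E(wP)-\mu\|wP\|^2+\mu\Big|\int w^2P\Big|^2.$$
Both $\mathcal Q_w(P)$ and $|P|^2$ are additive under concatenation of maps.

**Lemma 6.** *Suppose that $(\lambda,\mu)$ is not realizable. For every smooth positive radial $w\in H^1(\mathbb R^d)$ there is $P\in\mathcal P$ with*
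$$|P|\le1,\qquad\mathcal Q_w(P)<\mathcal E(w)-\lambda\|w\|^2.\tag{11}$$

*Proof.* Suppose there is no such $P$, and put $b_0=\mathcal E(w)-\lambda\|w\|^2$. In $C_{0,\mathrm{rad}}(\mathbb R^d)\times\mathbb R$, the convex cone $\{(|P|^2,\mathcal Q_w(P)):P\in\mathcal P\}$ is then disjoint from the open convex set $\{(f,b):\sup f<1,\ b<b_0\}$.

By the Hahn–Banach theorem there are a finite radial measure $\tau\ge0$ and a number $\alpha\ge0$, not both zero, with
$$\int|P|^2d\tau+\alpha\mathcal Q_w(P)\ge0\ge\tau(\mathbb R^d)+\alpha b_0\qquad(P\in\mathcal P).$$
This excludes $\alpha=0$, so we may take $\alpha=1$. The radial Radon measure $V_0=w^{-2}\tau$ satisfies
$$\mathcal E(w)+\int w^2dV_0\le\lambda\|w\|^2.\tag{12}$$
For test functions $\psi$ of angular degree $0$ or $1$, it also satisfies
$$\mathcal E(\psi)+\int\psi^2dV_0+\mu\langle\psi,w\rangle^2\ge\mu\|\psi\|^2.\tag{13}$$
By approximation, (13) extends to compactly supported Lipschitz functions of those degrees.

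The radial operator induced by $-\Delta$ increases with the angular degree, and $\xi\mapsto\xi^s$ is operator monotone. So replacing a spherical harmonic of degree $l\ge2$ by one of degree $1$ with the same norm does not increase $\mathcal E$. It changes no other term in (13). Expanding in spherical harmonics proves (13) for every $\psi\in C_c^\infty(\mathbb R^d)$.

Let $V=V_0*\phi_r$, where $\phi_r$ is a radial mollifier of width $r$. Average (13) over translates of $\psi$. Since translation is continuous in $L^2$, we get
$$\mathcal E(\psi)+\int V\psi^2+\mu\langle\psi,w\rangle^2\ge(\mu-o(1))\|\psi\|^2\qquad(r\to0),$$
uniformly in $\psi$. Thus $\lambda_2(B_R,V)\ge\mu-o(1)$ for every $R$.

By (12), a cutoff of $w$ shows that $\lambda_1(B_R,V)<\lambda+\epsilon$ if we take first $R$ large and then $r$ small. So $(\lambda,\mu)$ is realizable, a contradiction. ∎

*Proof of Theorem 2.* Suppose that $(\lambda,\mu)$ is not realizable. Choose a real $u\in C_c^\infty(\Omega)$ with $\|u\|=1$ such that $\mathcal E(u)+\int Wu^2<\lambda$ and
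$$\mathcal E(\psi)+\int W\psi^2-\mu\|\psi\|^2+\mu\langle\psi,u\rangle^2\ge0\qquad(\psi\in H_0^s(\Omega)).\tag{14}$$
Any sufficiently good approximation of the ground state works. Indeed, for the ground state itself the left side of (14) is at least $\min(\lambda_1,\lambda_2-\mu)\|\psi\|^2$.

*Choice of centre.* We adapt Weinberger's centre-of-mass argument. Let $\chi$ be an $L^2$-normalized radial Gaussian, and let $\eta>0$. Let $D$ be a closed ball centred at $0$ that contains $\Omega$. For $a\in D$, define $w_a>0$ by
$$w_a(x)^2=\int_{O(d)}u(a+Ox)^2\,dO+\eta\chi(x)^2,$$
where $dO$ is the Haar probability measure.

The map $a\mapsto w_a$ is continuous into $H^1$. Hence, for fixed $P$, condition (11) with $w=w_a$ is open in $a$. By Lemma 6 and compactness, there are $P_1,\dots,P_J\in\mathcal P$ and a continuous partition of unity $(\varphi_j)$ on $D$ such that $P_j$ satisfies (11) for $w_a$ whenever $\varphi_j(a)>0$. The concatenation of the maps $\sqrt{\varphi_j(a)}\,P_j$ then satisfies (11) for $w_a$.

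Replace all its blocks $g_ix$ by the single block $g_ax$, where $g_a=(\sum_ig_i^2)^{1/2}$. This preserves $|P|$ and $|\int w_a^2P|$. It does not increase $\mathcal E(w_aP)$, by (F1) and the inequality $\mathcal E(|\mathbf f|)\le\mathcal E(\mathbf f)$ in dimension $d+2$. We obtain compactly supported Lipschitz maps $P_a=(g_ax,q_a)$ satisfying (11), with $q_a$ radial and vector-valued, and with $g_a\ge0$ continuous in $a$.

The vector field
$$\Theta(a)=\int g_a(x-a)\,(x-a)\,u(x)^2\,dx$$
is continuous, and $a\cdot\Theta(a)\le0$ on $\partial D$. By Brouwer's theorem it vanishes at some $a\in D$. Move the origin to this point, and write $w=w_a$ and $P=P_a$. Then
$$\int u^2P=\int w^2P-\eta\int\chi^2P.$$
Indeed, the first block vanishes in all three integrals, and the other components are radial. Since $|P|\le1$ is radial,
$$\Big|\int u^2P\Big|^2\le\Big|\int w^2P\Big|^2+2\eta,\qquad\|uP\|^2\ge\|wP\|^2-\eta.\tag{15}$$

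*Comparison of energies.* Define the Hilbert-space-valued function
$$\mathbf u(x)=\big(O\mapsto u(Ox),\ \sqrt\eta\,\chi(x)\big)\in L^2(O(d))\oplus\mathbb R.$$
Then $|\mathbf u|=w$. Since $P(x)\cdot P(y)\le1$ and $\mathbf u(x)\cdot\mathbf u(y)\le w(x)w(y)$,
$$\mathcal E(\mathbf u\otimes P)-\mathcal E(wP)=\iint K(x-y)\,P(x)\cdot P(y)\,\big[w(x)w(y)-\mathbf u(x)\cdot\mathbf u(y)\big]\le\mathcal E(\mathbf u)-\mathcal E(w).$$
Because $P$ is equivariant under $O(d)$,
$$\mathcal E(\mathbf u\otimes P)=\mathcal E(uP)+\eta\mathcal E(\chi P),\qquad\mathcal E(\mathbf u)=\mathcal E(u)+\eta\mathcal E(\chi).$$

Sum (14) over the components of $uP$. Using the last two displays, (15) and (11), we get
$$\begin{aligned}0&\le\mathcal Q_w(P)-\mathcal E(w)+\mathcal E(u)+\int Wu^2+\eta\big(\mathcal E(\chi)+3\mu\big)\\&<\mathcal E(u)+\int Wu^2-\lambda+\eta\big(\mathcal E(\chi)+3\mu\big).\end{aligned}$$
The right side is negative for small $\eta$, a contradiction.

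For $(-\Delta+M^2)^s$, the form is $M^{2s}\|u\|^2$ plus a difference form with a positive radial kernel. The mass term cancels in the energy comparisons, and $(\xi+M^2)^s$ is operator monotone. The same proof therefore applies. ∎

## 5. Proof of Theorem 3

### (a) The sharp bound

Theorem 2 and scaling give $\mathcal R(\Omega,W)\le\Lambda$. For sharpness, we approximate the eigenvalues of $(B,V)$ by those of perforated domains, following the idea of Cioranescu and Murat [CM]. Uniformly bounded almost-everywhere convergence of potentials implies convergence of eigenvalues, so we may assume $0\le V\in C_c(B)$.

At each $x_i\in h\mathbb Z^d$ with $V(x_i)>0$, place a closed ball $D_i$ of Riesz capacity $h^dV(x_i)$. Its equilibrium measure $\pi_i$ has this mass, and has a continuous Riesz potential that is at most $1$ and equals $1$ on $D_i$. The radii are $O(h^{d/(d-2s)})=o(h)$. Thus $B^h=B\setminus\bigcup D_i$ is smooth and connected for small $h$.

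Let $G$ be the Green operator of $B$. Its kernel is bounded by the Riesz kernel and differs from it by a continuous function on $B\times B$. Given $f\in C_c(B)$, let $u=G(f-Vu)$ be the continuous solution of $(A+V)u=f$ in $B$. Put
$$u_h=Gf-\sum_iG(u\pi_i).$$

At each $x$, separate from the sum the term belonging to the nearest lattice point. The other terms form a Riemann sum converging uniformly to $G(Vu)(x)$, since those within distance $r$ of $x$ contribute $O(r^{2s})$. The separated term is uniformly bounded, has $L^1$ norm $O(h^{2s})$, and equals $u(x)+o(1)$ uniformly on the holes.

Hence $u_h\to u$ in $L^2(B)$, while $u_h\to0$ uniformly on the holes. Also $Au_h=f$ in $B^h$, and $u_h=0$ outside $B$. The maximum principle gives $\|u_h-G_{B^h}f\|_\infty\to0$, where $G_{B^h}$ is the Green operator of $B^h$.

So $G_{B^h}$ converges strongly to the inverse of $A+V$ on $B$. These operators are self-adjoint and uniformly bounded into $H_0^s(B)$, which embeds compactly in $L^2(B)$. The convergence therefore holds in norm, and $\lambda_j(B^h)\to\lambda_j(B,V)$.

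### (b) The explicit upper bound

Let $\gamma=(d+2s)/(d-2s)$ and $U=(1+|x|^2)^{s-d/2}$. Then $AU=cU^\gamma=:qU$, with $c>0$. Let $P:\mathbb R^d\to\mathbb S^d$ be inverse stereographic projection. Differentiating the equation for $U$ along translations and dilations gives $A(UP)=\gamma qUP$. Taking the scalar product with $P$,
$$\int K(x-y)\big(1-P(x)\cdot P(y)\big)U(y)\,dy=(\gamma-1)q(x)U(x).\tag{16}$$

Let $u$ be the normalized ground state of $\Omega$. By Hersch's balancing lemma [He], we may translate and dilate $\Omega$ so that $\int Pu^2=0$. Then
$$\lambda_2-\lambda_1\le\mathcal E(uP)-\mathcal E(u)=\iint K(x-y)\big(1-P(x)\cdot P(y)\big)u(x)u(y).$$
Use the inequality
$$2u(x)u(y)\le u(x)^2\frac{U(y)}{U(x)}+u(y)^2\frac{U(x)}{U(y)}.$$
With (16), it bounds the double integral by $(\gamma-1)\int qu^2$. With $AU=qU$, it also gives $\int qu^2\le\mathcal E(u)=\lambda_1$. Thus $\mathcal R(\Omega)\le\gamma$, and (a) gives $\Lambda\le\gamma$.

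### (c) Non-attainment

Suppose that $\mathcal R(\Omega)=\Lambda$. Write $\lambda=\lambda_1(\Omega)$ and $\mu=\lambda_2(\Omega)$, so that $\mu>\lambda$. Let $u\ge0$ be the normalized ground state.

Choose a ball $D$ at positive distance from $\Omega$, and define the compact operator
$$C:L^2(\Omega)\to L^2(D),\qquad Cf=(K*f)|_D.$$
Given a bounded $W\ge0$ and $\tau>0$, consider $\Omega\cup D$ with the potential $\varepsilon W$ on $\Omega$ and $(\varepsilon\tau)^{-1}$ on $D$. Its operator is a block matrix with off-diagonal entries $-C$ and $-C^*$.

Let $A_\Omega$ and $A_D$ be the Dirichlet operators on the two parts. Eliminating the $D$-component at energy $E$ leaves
$$A_\Omega+\varepsilon W-C^*\big(A_D+(\varepsilon\tau)^{-1}-E\big)^{-1}C=A_\Omega+\varepsilon S+o(\varepsilon),\qquad S=W-\tau C^*C.$$
Since $C$ is compact, the error is $o(\varepsilon)$ in operator norm, uniformly for bounded $E$. The first two eigenvalues are therefore
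$$\lambda+\varepsilon\langle u,Su\rangle+o(\varepsilon),\qquad\mu+\varepsilon\min_\psi\langle\psi,S\psi\rangle+o(\varepsilon),$$
where $\psi$ ranges over unit vectors in the $\mu$-eigenspace.

By (a), their ratio is at most $\mu/\lambda$. Hence
$$\min_Z\operatorname{Tr}(ZS)\le\langle u,Su\rangle,$$
where $Z$ ranges over nonnegative operators of trace $\lambda/\mu$ on that eigenspace. This set is compact and convex, and $S$ is linear in $(W,\tau)$. By the minimax theorem, a single $Z$ works for all $(W,\tau)$.

Write $Z=\sum_i\psi_i\otimes\psi_i$ and $\Psi=(\psi_i)$. Letting $\tau\to0$ and varying $W$ gives $|\Psi|\le u$ almost everywhere. Since $\|\Psi\|^2=\lambda/\mu<1$, the inequality is strict on a set of positive measure. As $K>0$, we have $|K*\Psi|<K*u$ on $D$, so $\|C\Psi\|<\|Cu\|$. Taking $W=0$ instead gives $\|C\Psi\|\ge\|Cu\|$, a contradiction. ∎

## References

[AB] M. S. Ashbaugh, R. D. Benguria, *A sharp bound for the ratio of the first two eigenvalues of Dirichlet Laplacians and extensions*, Ann. of Math. 135 (1992).

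[BBDG] J. Benedikt, V. Bobkov, R. N. Dhara, P. Girg, *Nonradiality of second eigenfunctions of the fractional Laplacian in a ball*, arXiv:2102.08298.

[BK] R. Bañuelos, T. Kulczycki, *Eigenvalue gaps for the Cauchy process and a Poincaré inequality*, J. Funct. Anal. 234 (2006); arXiv:math/0408267.

[Bo] K. Bogdan, *Representation of α-harmonic functions in Lipschitz domains*, Hiroshima Math. J. 29 (1999).

[BP] V. Bobkov, E. Parini, *Non-validity of the Szegő–Weinberger inequality for the fractional Laplacian*, arXiv:2612.03641.

[CM] D. Cioranescu, F. Murat, *A strange term coming from nowhere*, in Topics in the Mathematical Modelling of Composite Materials, Birkhäuser, 1997.

[CZ] H. Chen, A. Zeng, *Universal inequality and upper bounds of eigenvalues for non-integer poly-Laplacian on a bounded domain*, Calc. Var. PDE 56 (2017).

[DFGP] N. De Nitti, X. Fernández-Real, F. Grube, H. Prasad, *Superharmonicity of the fractional ground state*, arXiv:2608.11686.

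[DFW] S. M. Djitte, M. M. Fall, T. Weth, *A generalized fractional Pohozaev identity and applications*, arXiv:2112.10653.

[DKK] B. Dyda, A. Kuznetsov, M. Kwaśnicki, *Eigenvalues of the fractional Laplace operator in the unit ball*, J. London Math. Soc. 95 (2017).

[FFTW] M. M. Fall, P. A. Feulefack, R. Y. Temgoua, T. Weth, *Morse index versus radial symmetry for fractional Dirichlet problems*, Adv. Math. 384 (2021).

[GNR] M. Goldman, M. Novaga, B. Ruffini, *Second variation of the fractional torsion energy and linear stability of the ball*, arXiv:2610.40240.

[Gr] G. Grubb, *Local and nonlocal boundary conditions for μ-transmission and fractional elliptic pseudodifferential operators*, Anal. PDE 7 (2014); arXiv:1403.7140.

[He] J. Hersch, *Quatre propriétés isopérimétriques de membranes sphériques homogènes*, C. R. Acad. Sci. Paris 270 (1970).

[HY] E. M. Harrell II, S. Yıldırım Yolcu, *Eigenvalue inequalities for Klein–Gordon operators*, J. Funct. Anal. 256 (2009).

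[PPW] L. E. Payne, G. Pólya, H. F. Weinberger, *On the ratio of consecutive eigenvalues*, J. Math. and Phys. 35 (1956).

[RS] X. Ros-Oton, J. Serra, *The Dirichlet problem for the fractional Laplacian: regularity up to the boundary*, J. Math. Pures Appl. 101 (2014).
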